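\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\D{\mathcal{D}}
\newcommand\FP{\mathrm{FP}}
\DeclareMathOperator\cd{cd}
\DeclareMathOperator\vcd{vcd}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Out{Out}
\DeclareMathOperator\lk{Lk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Coherent cubulated hyperbolic groups]{Coherent cubulated hyperbolic groups have dimension at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an infinite hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. We prove that $G$ is coherent if and only if it is virtually of the form $K\rtimes\Z$, where $K$ is a free product of a free group and finitely many closed surface groups. The main tools are Kielak's virtual fibering theorem and a splitting theorem of Dicks and Dunwoody. In particular, $G$ is incoherent whenever its virtual cohomological dimension is at least four.
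\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{coherent} if each of its finitely generated subgroups is finitely presented; see~\cite{Wise} for a survey. It is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. We write $\cd$ and $\vcd$ for cohomological and virtual cohomological dimension over $\Z$, and $A(\Gamma)$ for the right-angled Artin group on a finite graph $\Gamma$.

Fundamental groups of $3$--manifolds are coherent~\cite{Scott}, as are free-by-cyclic groups~\cite{FH}. It is an open problem to determine which hyperbolic groups are coherent, and even whether a coherent hyperbolic group can have dimension greater than three. For cocompact lattices in $\mathrm{SO}(n,1)$, the expected negative answer is part of a conjecture of Kapovich~\cite{Kapovich}.

For cubulated hyperbolic groups, dimension two is understood. Kielak and Linton~\cite{KL} showed that a two-dimensional such group is virtually free-by-cyclic exactly when its second $L^2$--Betti number vanishes, and Fisher~\cite{FisherCD} extended this to virtually RFRS groups. A recent preprint of Fisher, Linton and S\'anchez-Peralta~\cite{FLS} shows that, still in dimension two, these conditions are equivalent to coherence.

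We settle both problems for cubulated groups of every dimension:

\begin{thm}\label{thm:main}
An infinite cubulated hyperbolic group is coherent if and only if it has a finite index subgroup of the form
\[(S_1*\cdots*S_r*F)\rtimes\Z,\]
where $r\geq 0$, each $S_i$ is a closed hyperbolic surface group, and $F$ is free of possibly infinite rank.
\end{thm}

\begin{cor}\label{cor:three}
A coherent cubulated hyperbolic group $G$ satisfies $\vcd G\leq 3$. Equality holds if and only if $G$ contains the fundamental group of a closed hyperbolic $3$--manifold.
\end{cor}

Hyperbolicity cannot be dropped, since $\Z^n$ is coherent. However, abelian subgroups account for all of the extra dimension:

\begin{thm}\label{thm:rank}
Let $G$ be a coherent group of type $\FP_\infty(\Q)$ which virtually embeds in a right-angled Artin group, and let $\rho$ be the largest rank of a free abelian subgroup of $G$. Then $\vcd G\leq\rho+2$.
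\end{thm}

This applies to every finitely generated coherent Coxeter group~\cite{HW10}. The bound is attained by the product of $\Z^{\rho-1}$ with a closed hyperbolic $3$--manifold group. Our methods do not reach hyperbolic groups that are not cubulated.

The proof iterates an idea of Koberda~\cite{Koberda}. To exclude hyperbolic $3$--manifold groups from right-angled Artin groups of large girth, he passes to a fibered subgroup and lets the fiber act on a Bass--Serre tree with finite quotient. A power of the monodromy, corrected by an element of the fiber, then stabilizes a given cell, so that the stabilizer is fibered in turn. We show that coherence produces a character whose kernel acts on a tree with finitely many orbits of one-ended vertex groups. Koberda's argument applies to these vertices, and each repetition of it adds a commuting monodromy. A hyperbolic group has room for only one. We also use the splitting of $A(\Gamma)$ at a vertex, as he does.

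Several other ideas are borrowed. Splicing inverses over two Novikov rings goes back to Ranicki~\cite{Ranicki}, and Fisher~\cite{FisherCD} used these rings to control the dimension of a kernel. The principle that coherence forces the second $L^2$--Betti number of an RFRS group to vanish is due to~\cite{FLS}. We cite that preprint from memory, and we claim no priority for this principle in any dimension. Section~\ref{sec:converse} follows the method of~\cite{JZL,JLS}. No proof below depends on a preprint.

\section{Reduction to RFRS groups and choosing a character}

Recall that $G$ is \emph{RFRS} if it has a chain $G=G_0\geq G_1\geq\cdots$ of finite index normal subgroups with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\Q)$. This property passes to subgroups, and right-angled Artin groups have it virtually~\cite{Agol08}. Cubulated hyperbolic groups virtually embed in right-angled Artin groups~\cite{Agol13,HW08}.

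All of our statements are unaffected by passing to a finite index subgroup. From now on, therefore, \emph{$G$ is a nontrivial finitely generated RFRS subgroup of some $A(\Gamma)$}. In particular, $G$ is torsion-free and $\cd G<\infty$. Any two elements of $G$ commute or generate a free group~\cite{Baudisch}, so solvable subgroups of $G$ are abelian.

Each $H\leq G$ satisfies the Atiyah conjecture~\cite{Schick}, and so $\Q H$ lies in its Linnell division ring $\D(H)$. We use the following standard properties; see~\cite[Chapter 10]{Luck} and~\cite{Kielak}.

\begin{enumerate}
\item[(D1)] If $K\leq H$ then $\D(K)\subseteq\D(H)$.
\item[(D2)] If $H'\leq H$ has finite index, then multiplication identifies $\D(H')\otimes_{\Q H'}\Q H$ with $\D(H)$.
\item[(D3)] If $H=K\rtimes\langle t\rangle$, then $\D(H)$ is the Ore ring of fractions of the skew Laurent polynomial ring $\D(K)[t^{\pm1}]=\D(K)\otimes_{\Q K}\Q H$.
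\end{enumerate}

Write $\D=\D(G)$. A complex of left $\Q H$--modules becomes exact over $\D(H)$ if and only if it does so over $\D$.

For a character $\chi\colon H\to\mathbb R$, the \emph{Novikov ring} $\widehat{\Q H}^{\chi}$ consists of the formal sums $\sum a_hh$ having, for each $c$, only finitely many nonzero terms with $\chi(h)<c$. Suppose that $\chi$ is nontrivial and integral, with kernel $K$. By (D3), the rings $\widehat{\Q H}^{\chi}$ and $\D(H)$ lie in a common division ring, that of skew Laurent series over $\D(K)$.

We need two theorems about these rings. The first is~\cite[Theorem 5.2]{Kielak}.

\begin{thm}[Kielak]\label{thm:kielak}
Let $B_*$ be a complex of finitely generated free $\Q G$--modules in nonnegative degrees, with $H_p(\D\otimes_{\Q G}B_*)=0$ for $p\leq n$. There are a finite index subgroup $G'\leq G$ and a nonempty open set $O\subseteq H^1(G';\mathbb R)$, invariant under nonzero scalars, such that
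\[H_p(\widehat{\Q G'}^{\chi}\otimes_{\Q G'}B_*)=0\qquad\text{for all }\chi\in O\text{ and }p\leq n.\]
\end{thm}

The second combines theorems of Sikorav and of Bieri--Renz; see~\cite{Fisher} for this form.

\begin{thm}\label{thm:sikorav}
Let $H$ be finitely generated, let $\chi\colon H\to\Z$ be nontrivial with kernel $K$, and let $M$ be a $\Q H$--module of type $\FP_\infty$. If $\Tor_p^{\Q H}(\widehat{\Q H}^{\pm\chi},M)=0$ for both signs and all $p\leq n$, then $M$ is of type $\FP_n$ over $\Q K$.
\end{thm}

It will matter that the characters we use on subgroups are restricted from finite index subgroups of $G$.

\begin{lemma}\label{lem:ambient}
Let $1\neq H\leq G$, and let $B_*$ be a complex of finitely generated free $\Q H$--modules in nonnegative degrees that becomes exact over $\D$. For every $n$ there are a finite index subgroup $G'\leq G$ and a character $\chi\colon G'\to\Z$, nontrivial on $H'=H\cap G'$, such that
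\[H_p(\widehat{\Q H'}^{\pm\chi}\otimes_{\Q H'}B_*)=0\qquad\text{for }p\leq n.\]
\end{lemma}

\begin{proof}
Choose $1\neq h\in H$. It survives in $H_1(G_i;\Q)$, where $G_i$ is the last term of the RFRS chain containing it. By (D2), we may replace $G$ and $H$ by $G_i$ and $H\cap G_i$.

Apply Theorem~\ref{thm:kielak} to $\Q G\otimes_{\Q H}B_*$. The characters of $G'$ that vanish on $H'$ form a proper subspace, so $O$ contains an integral character $\chi$ outside it. The bimodule $\Q[G'H]\cong\Q G'\otimes_{\Q H'}\Q H$ is a direct summand of $\Q G$. Hence $\widehat{\Q G'}^{\pm\chi}\otimes_{\Q H'}B_*$ is exact in degrees at most $n$. Finally, restricting supports to $H'$ exhibits $\widehat{\Q H'}^{\pm\chi}$ as a direct summand of the right $\Q H'$--module $\widehat{\Q G'}^{\pm\chi}$.
\end{proof}

\section{Splitting the kernel of a character}

In this section and the next, \emph{we assume that $G$ is coherent}. We write $I_H$ for the augmentation ideal of $\Q H$.

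Let $1\neq H\leq G$ be finitely generated. Let $C$ be the module of rational $1$--chains of a locally finite Cayley graph of $H$, and let $Z\leq C$ be the module of cycles. Thus $C/Z\cong I_H$.

Choose elements of $Z$ that form a basis for the span of $Z$ in $\D(H)\otimes_{\Q H}C$, and complete them to a basis of the whole space using elements of $C$. These two finite sets freely generate submodules $Y\leq Z$ and $U\leq C$. The map
\[\Theta\colon Y\oplus U\longrightarrow C\]
becomes an isomorphism over $\D(H)$. Put $M=Z/Y$.

Let $H'\leq H$ have finite index. We call a nontrivial character $\chi\colon H'\to\Z$ \emph{adapted} if $\Theta$, viewed as a map of $\Q H'$--modules, becomes an isomorphism over both rings $R^{\pm}=\widehat{\Q H'}^{\pm\chi}$. Adapted characters exist, by Lemma~\ref{lem:ambient} applied to the two-term complex $\Theta$.

\begin{lemma}\label{lem:splice}
Let $K$ be the kernel of an adapted character. As $\Q K$--modules, $C/Y$ is projective and $M$ is finitely generated.
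\end{lemma}

\begin{proof}
Fix $\Q H'$--bases of $Y$ and of $C$, the latter consisting of edges. For a basis element $b$ and $g\in H'$, assign to $gb$ the \emph{height} $\chi(g)$. The inclusion $Y\to C$ changes heights by at most some constant $c$.

For $v\in C$, let $y^\pm(v)\in R^\pm\otimes Y$ be the first component of $\Theta^{-1}(v)$, computed over $R^\pm$. Truncating by height, set
\[\sigma(v)=y^+(v)_{<0}+y^-(v)_{\geq0}.\]
Both sums are finite, so $\sigma(v)\in Y$. The map $\sigma$ is $\Q K$--linear because $K$ preserves heights, and it is the identity on $Y$. Thus $Y$ is a direct summand of the free $\Q K$--module $C$, which proves the first claim.

Now let $z\in Z$. By (D2), $z$ lies in the span of $Y$ over $\D(H')$. Computing $\Theta^{-1}(z)$ in a division ring containing both $\D(H')$ and $R^\pm$, we find that its second component vanishes. So $y^\pm(z)$ maps to $z$.

The element $\sigma(z)-y^+(z)$ is supported in nonnegative heights, and $\sigma(z)-y^-(z)$ is supported in negative heights. Both map to $\sigma(z)-z$, which is therefore supported in heights between $-c$ and $c$. It follows that
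\[Z=Y+Z_0,\]
where $Z_0$ is the module of cycles of the subgraph $X_0$ formed by the edges of those heights.

The group $K$ acts freely on $X_0$ with finite quotient. There are thus finitely many orbits of components, and the stabilizer $A$ of a component is finitely generated. By coherence $A$ is finitely presented, so the cycles of that component form a finitely generated $\Q A$--module. Hence $Z_0$ is finitely generated over $\Q K$, and so is its quotient $M$.
\end{proof}

\begin{lemma}\label{lem:vanish}
We have $H_p(L;\D)=0$ for all $L\leq G$ and $p\geq2$. Moreover, $\Tor_p^{\Q H}(\D,M)=0$ for all $p\geq0$.
\end{lemma}

\begin{proof}
Choose an adapted character and write $H'=K\rtimes\langle t\rangle$. By Lemma~\ref{lem:splice}, the module
\[\D(K)[t^{\pm1}]\otimes_{\Q H'}M=\D(K)\otimes_{\Q K}M\]
has finite dimension over $\D(K)$. It is therefore torsion over $\D(K)[t^{\pm1}]$. By (D3) we get $\D\otimes_{\Q H'}M=0$, and so $\D\otimes_{\Q H}M=0$.

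Taking tensor products over $\Q H$, the map $\D\otimes Y\to\D\otimes Z$ is thus onto. Its composite with $\D\otimes Z\to\D\otimes C$ is injective. So the first map is bijective and the second is injective. The kernel of the second is $\Tor_1(\D,I_H)=H_2(H;\D)$. As $H$ was an arbitrary nontrivial finitely generated subgroup, passing to direct limits gives $H_2(L;\D)=0$ for every $L\leq G$.

For higher degrees, we induct on the number of vertices of a graph $\Lambda$ such that $L$ embeds in $A(\Lambda)$. The empty graph presents no difficulty. If $v$ is a vertex, then $A(\Lambda)$ is an HNN extension of $A(\Lambda\setminus\{v\})$ over $A(\lk(v))$. So $L$ acts on a tree whose vertex stabilizers $L_x$ and edge stabilizers $L_e$ embed in $A(\Lambda\setminus\{v\})$. For $p\geq3$, the outer terms of the Mayer--Vietoris sequence
\[\bigoplus H_p(L_x;\D)\longrightarrow H_p(L;\D)\longrightarrow\bigoplus H_{p-1}(L_e;\D)\]
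vanish by induction. This proves the first assertion.

Finally, $Y$ is free and $\D\otimes Y\to\D\otimes Z$ is injective. For $p\geq1$ we conclude that
\[\Tor_p(\D,M)\cong\Tor_p(\D,Z)\cong H_{p+2}(H;\D)=0.\qedhere\]
\end{proof}

To pass from modules to trees, we use the following.

\begin{thm}[Dicks--Dunwoody]\label{thm:dd}
Let $K$ be a torsion-free group, $\Phi$ a free $\Q K$--module, and $d\colon K\to\Phi$ a derivation. Then $K$ acts on a tree, without inversions and with trivial edge stabilizers, so that $d$ is inner on every vertex stabilizer.
\end{thm}

This is a case of the Almost Stability Theorem~\cite[Theorem III.8.5]{DD}. Indeed, view $\Phi$ as the finitely supported functions on a free $K$--set. Then $d(k)=kf-f$ for some function $f$ of arbitrary support, and that theorem makes the almost equality class $f+\Phi$ into the vertex set of such a tree.

\begin{prop}\label{prop:split}
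Let $1\neq H\leq G$ be of type $\FP_\infty(\Q)$. There are a finite index subgroup $G'\leq G$ and a character $\chi\colon G'\to\Z$, nontrivial on $H\cap G'$, such that
\[H\cap\ker\chi=K_1*\cdots*K_r*F,\]
where $r\geq0$, the group $F$ is free, and each $K_j$ is one-ended and of type $\FP_\infty(\Q)$.
\end{prop}

\begin{proof}
The module $M$ has a resolution by finitely generated free $\Q H$--modules. By Lemma~\ref{lem:vanish}, the complex of these free modules becomes exact over $\D$. Apply Lemma~\ref{lem:ambient} to its direct sum with $\Theta$, taking $n>\cd G$. We obtain $G'$ and a character $\chi$ whose restriction to $H\cap G'$ is adapted. Put $K=H\cap\ker\chi$. By Theorem~\ref{thm:sikorav}, $M$ is of type $\FP_n$ over $\Q K$. It is then of type $\FP_\infty$, since $\Q K$ has global dimension less than $n$.

We have $I_H=(C/Y)/M$, with $C/Y$ projective over $\Q K$. Add a complement to $C/Y$ to make it free. Then $M$ involves only finitely many basis elements. Also, $I_K$ is a direct summand of $I_H$, by means of a $K$--equivariant retraction of sets $H\to K$. Consequently, $I_K$ is a direct summand of a module $N\oplus\Phi$, where $N$ is of type $\FP_\infty$ and $\Phi$ is free. Denote the inclusion and the retraction by
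\[(\alpha,\delta)\colon I_K\longrightarrow N\oplus\Phi,\qquad \pi_1+\pi_2\colon N\oplus\Phi\longrightarrow I_K.\]
As $N$ is finitely generated, there is a finitely generated $A\leq K$ with $\pi_1(N)\subseteq\Q K\cdot I_A$.

Apply Theorem~\ref{thm:dd} to $d(k)=\delta(k-1)$, and let $x$ be a vertex of the resulting tree. There is a $w\in\Phi$ with $d(k)=(k-1)w$ for all $k$ in the stabilizer $K_x$. For such $k$,
\[(k-1)(1-\pi_2w)=\pi_1\alpha(k-1)\in\Q K\cdot I_A.\]
So $K_x$ fixes the image of $1-\pi_2w$ in $\Q[K/A]$. This image has augmentation one, so its support is a nonempty finite $K_x$--invariant subset of $K/A$. Thus every $K$--orbit of vertices contains a vertex $x$ for which $A_x=A\cap K_x$ has finite index in $K_x$.

The group $A$ is the free product of a free group and of one stabilizer $A_x$ for each $A$--orbit of vertices. Since $A$ is finitely generated, these factors are finitely generated, and only finitely many are nontrivial. As $K$ is torsion-free, the same two statements follow for the factors $K_x$ of $K$. The theorems of Grushko and Stallings now give $K=K_1*\cdots*K_r*F$, with each $K_j$ finitely generated and one-ended.

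The finitely generated module $\Q K\otimes_{\Q K_j}I_{K_j}$ is a direct summand of $I_K$. It is hence a summand of $N\oplus\Phi_0$ for a finitely generated free module $\Phi_0$, and so is of type $\FP_\infty$. Induction from a subgroup is exact and detects finite generation. By Schanuel's lemma, $I_{K_j}$ is of type $\FP_\infty$ as well.
\end{proof}

\section{Normal subgroups with free abelian quotient}

We now prove Theorem~\ref{thm:rank}. Let $\rho\geq1$ be the largest rank of a free abelian subgroup of $G$. The following is the form of Koberda's argument that we iterate.

\begin{lemma}\label{lem:monodromy}
Let $K=K_1*\cdots*K_r*F$ be as in Proposition~\ref{prop:split}, and suppose that $K$ is normal in a group $E$ with $E/K\cong\Z^m$. Then the normalizer $E_j$ of $K_j$ in $E$ satisfies $E_j/K_j\cong\Z^m$.
\end{lemma}

\begin{proof}
The $K$--conjugates of the $K_j$ are the maximal finitely generated one-ended subgroups of $K$. So $E$ permutes their $r$ conjugacy classes. If $u\in E$ fixes the class of $K_j$, then $f^{-1}u\in E_j$ for some $f\in K$. The image of $E_j$ in $E/K$ thus has finite index. A nontrivial free factor is its own normalizer, so $E_j\cap K=K_j$.
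\end{proof}

Abelian subgroups will be detected as follows.

\begin{lemma}\label{lem:class}
Let $N$ be a free or hyperbolic normal subgroup of $E\leq G$, with $E/N$ free abelian of finite rank. If a subgroup of rank $j$ in $E/N$ fixes a nontrivial conjugacy class of $N$, then $j+1\leq\rho$.
\end{lemma}

\begin{proof}
Let $x$ represent the class. The centralizer of $x$ in $E$ has image of rank at least $j$ in $E/N$, and it meets $N$ in an infinite cyclic group. It is therefore polycyclic of Hirsch length at least $j+1$. Being a solvable subgroup of $G$, it is abelian.
\end{proof}

The iteration will end at a free-by-cyclic group. To handle that case, we recall four known results.

\begin{enumerate}
\item[(F1)] Let $L=F\rtimes\langle t\rangle$ be finitely generated, with $F$ free of any rank. Then $L$ is an HNN extension, with stable letter $t$, of a finitely generated subgroup $W\leq F$ over a free factor of $W$~\cite{FH}. Such an extension is hyperbolic unless it contains $\mathrm{BS}(1,d)$ for some $d\geq1$~\cite{Mutanguha}.

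\item[(F2)] If $L$ is a torsion-free one-ended hyperbolic group other than a closed surface group, then some nontrivial conjugacy class has a finite $\Out(L)$--orbit. Indeed, if $\Out(L)$ is infinite then $L$ splits over $\Z$~\cite{BF}, and we take a generator of an edge group of the canonical JSJ splitting~\cite{Bowditch}.

\item[(F3)] An abelian group of mapping classes of a closed orientable hyperbolic surface is virtually cyclic, or has a finite orbit of essential simple closed curves~\cite{BLM}.

\item[(F4)] A finitely generated abelian subgroup of $\Out(F_n)$ is virtually cyclic, or has a finite orbit of conjugacy classes of proper nontrivial free factors. Indeed, for $n\geq2$, a subgroup with no such orbit contains a fully irreducible element~\cite{HM}, whose centralizer is virtually cyclic~\cite{BFH97}.
\end{enumerate}

\begin{lemma}\label{lem:bottom}
Let $F\leq L$ be normal subgroups of $E\leq G$, with $F$ free and $L$ finitely generated and one-ended. Suppose that
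\[L/F\cong\Z,\qquad E/L\cong\Z^k,\qquad E/F\cong\Z^{k+1}.\]
Then $k\leq\rho$. If $k=\rho$, then $L$ is a closed hyperbolic surface group.
\end{lemma}

\begin{proof}
Suppose first that $L$ is hyperbolic. If it is not a surface group, then (F2) and Lemma~\ref{lem:class} give $k+1\leq\rho$. If it is a surface group, we may assume it orientable after passing to finite index subgroups of $L$ and $E$. By (F3), a subgroup of $E/L$ of rank at least $k-1$ fixes a nontrivial conjugacy class, and so $k\leq\rho$.

Suppose now that $L$ is not hyperbolic. We show that $k+1\leq\rho$. By (F1), and since solvable subgroups of $G$ are abelian, $L$ contains $\Z^2$. So the $E$--invariant set
\[\mathcal C=\{x\in F\setminus\{1\}: x\text{ commutes with some }g\in L\setminus F\}\]
is nonempty.

We claim that each $x\in\mathcal C$ is conjugate in $F$ into the group $W$ of (F1). Let $T$ be the Bass--Serre tree of the HNN extension, so that all elliptic elements lie in $F$. An element $g\in L\setminus F$ commuting with $x$ has an axis, on which $\langle x,g\rangle$ acts by translations. Some $x^ag^b$ with $(a,b)\neq(0,0)$ acts trivially on this axis and so lies in $F$. Thus $b=0$, and $x$ fixes the axis pointwise. The axis maps onto the line $F\backslash T$, which proves the claim.

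In particular, a finitely generated free factor of $F$ contains a conjugate of every element of $\mathcal C$. Consider the free factor systems of finite total rank that carry $\mathcal C$ in this sense. They satisfy the descending chain condition, and any two have a common refinement carrying $\mathcal C$. Both facts reduce to the finite rank case~\cite[\S2.6]{BFH00} inside a finitely generated free factor of $F$. There is thus a unique smallest such system, and $E$ permutes its finitely many conjugacy classes.

We may therefore choose a nontrivial finitely generated free factor $A$ of $F$ whose conjugacy class has a finite $E$--orbit, and whose rank is least with this property. As in Lemma~\ref{lem:monodromy}, its normalizer $E_A$ satisfies $E_A/A\cong\Z^{k+1}$. By minimality and (F4), the image of $E_A/A$ in $\Out(A)$ is virtually cyclic. The kernel has rank at least $k$, and Lemma~\ref{lem:class} gives $k+1\leq\rho$.
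\end{proof}

\begin{prop}\label{prop:iterate}
Let $L$ be a one-ended normal subgroup of $E\leq G$, of type $\FP_\infty(\Q)$, with $E/L\cong\Z^k$. Then $\cd L+k\leq\rho+2$. If $k=\rho$, then $L$ is a closed hyperbolic surface group.
\end{prop}

\begin{proof}
Fel'dman's theorem~\cite[Theorem 5.5]{Bieri} gives $\cd_\Q E=\cd_\Q L+k$. Hence $k\leq\cd G$, and we may argue by downward induction on $k$.

Apply Proposition~\ref{prop:split} to $L$, and put $L'=L\cap G'$ and $E'=E\cap G'$. The group
\[K=L\cap\ker\chi=K_1*\cdots*K_r*F\]
is the kernel of the map $E'\to(E/L)\times\Z$ whose second coordinate is $\chi$. Since $\chi$ is nontrivial on $L'$, we have $E'/K\cong\Z^{k+1}$. Note also that $\cd L=\cd L'\leq\cd K+1$.

Suppose that $r>0$. By Lemma~\ref{lem:monodromy} and induction,
\[\cd K_j+(k+1)\leq\rho+2\qquad\text{for every }j.\]
As $\cd K=\max_j\cd K_j$, the required inequality follows. One-ended groups have dimension at least two, so in this case $k<\rho$.

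Suppose that $r=0$. Then $\cd L=2$, and Lemma~\ref{lem:bottom} applies to $K\leq L'\leq E'$. It gives $k\leq\rho$. In the case of equality, $L'$ is a closed hyperbolic surface group, and hence so is its torsion-free finite extension $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Proposition~\ref{prop:split}, applied to $H=G$, gives a finite index subgroup
\begin{equation}\label{eq:fiber}
G'=(K_1*\cdots*K_r*F)\rtimes\Z.
\end{equation}
By Lemma~\ref{lem:monodromy}, Proposition~\ref{prop:iterate} applies to each $K_j$ with $k=1$. Thus $\cd K_j\leq\rho+1$, and $\cd G'\leq\rho+2$.
\end{proof}

\section{Cyclic extensions of free products of surface groups}\label{sec:converse}

We no longer assume that $G$ is coherent. Let $\mathcal S$ be the class of free products of a free group with any number of closed hyperbolic surface groups. By the Kurosh Subgroup Theorem, $\mathcal S$ is closed under taking subgroups. Its finitely generated members are finitely presented.

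\begin{lemma}\label{lem:converse}
If some character $\chi\colon G\to\Z$ has kernel in $\mathcal S$, then $G$ is coherent.
\end{lemma}

\begin{proof}
Let $H\leq G$ be finitely generated. We may assume that $\chi(H)\neq0$. Then $H=K\rtimes\langle t\rangle$, where $K$ is the free product of a free group and surface groups $S_i$.

The group $H$ acts by conjugation on the set $\Omega$ of $K$--conjugates of the $S_i$. The orbits give nonzero submodules of $H_1(K;\Q)$ whose sum is direct. Since $H_1(K;\Q)$ is finitely generated over the noetherian ring $\Q[t^{\pm1}]$, there are finitely many orbits. Each stabilizer is isomorphic to some $S_i$ or $S_i\rtimes\Z$. The permutation module $\Q\Omega$ is therefore of type $\FP_\infty$ over $\Q H$.

Let $\Delta$ be the kernel of the augmentation $\Q H\oplus\Q\Omega\to\Q$. The exact sequence
\begin{equation}\label{eq:delta}
0\longrightarrow I_H\longrightarrow\Delta\longrightarrow\Q\Omega\longrightarrow0
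\end{equation}
shows that $\Delta$ is finitely generated. The free product decomposition of $K$, with additional trivial vertex groups, makes $H\sqcup\Omega$ the vertex set of a $K$--tree with trivial edge stabilizers. The boundary map identifies the $1$--chains of this tree with $\Delta$, so $\Delta$ is free over $\Q K$.

As $H/K\cong\Z$, it follows that $\Delta$ has projective dimension at most one over $\Q H$. It also follows that
\[\Tor_1^{\Q H}(\D(K)[t^{\pm1}],\Delta)=\Tor_1^{\Q K}(\D(K),\Delta)=0.\]
Ore localization is flat, so $\Tor_1^{\Q H}(\D,\Delta)=0$. The kernel $P$ of a surjection $(\Q H)^n\to\Delta$ is thus projective, and $\D\otimes P$ has finite dimension.

Write $P$ as a direct summand of a free module. The space $\D\otimes P$ involves only finitely many coordinates. So does $P$, because $\Q H\subseteq\D$. Hence $P$ is finitely generated and $\Delta$ is of type $\FP_\infty$. By~\eqref{eq:delta}, the group $H$ is of type $\FP_\infty(\Q)$.

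By a theorem of Bieri and Strebel~\cite[Theorem A]{BS}, a group $K\rtimes\Z$ of type $\FP_2(\Q)$ is an HNN extension whose base and associated subgroups are finitely generated subgroups of $K$. Here the base lies in $\mathcal S$ and so is finitely presented. Therefore $H$ is finitely presented.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:three}]
Let $G$ be hyperbolic, so that it is of type $\FP_\infty(\Q)$ and $\rho=1$. If $G$ has a finite index subgroup of the stated form, then it is coherent by Lemma~\ref{lem:converse}.

Conversely, let $G$ be coherent, and take $G'$ as in~\eqref{eq:fiber}. Proposition~\ref{prop:iterate} applies to each $K_j$ with $k=1=\rho$. So each $K_j$ is a closed hyperbolic surface group. This proves the theorem, and shows that $\cd G'\leq3$.

If $r=0$, then $\cd G'\leq2$, and $G$ contains no closed hyperbolic $3$--manifold group. If $r>0$, then Lemma~\ref{lem:monodromy} gives a subgroup $K_1\rtimes\Z$ containing no copy of $\Z^2$. By Thurston's hyperbolization theorem for surface bundles~\cite{Otal}, this subgroup is virtually a closed hyperbolic $3$--manifold group, and $\cd G'=3$.
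\end{proof}

\end{document}
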